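\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\G}{\Gamma}
\newcommand{\bk}{\backslash}
\newcommand{\e}{\epsilon}
\newcommand{\bA}{\mathbb A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\fq}{\mathfrak q}
\newcommand{\br}{\mathbf r}
\newcommand{\tG}{\widetilde G}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tam}{Tam}

\begin{document}
\title[Shrinking targets without temperedness]{Shrinking targets without temperedness and the Sarnak--Xue conjecture for classical groups}
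\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove logarithm laws with the optimal exponent for orbits of $H$ in $\G\bk(H\times L)$ hitting shrinking balls. Here $\G$ is a congruence lattice coming from an anisotropic classical group or from $\SL_n$, and no temperedness is assumed. The main ingredient is a bound for the number of lattice points that are close to the identity in $L$. The same bound gives the counting conjecture of Sarnak and Xue and optimal lifting for these groups, as well as the Sarnak--Xue multiplicity conjecture for cocompact lattices of classical type.
\end{abstract}
\maketitle

\section{Introduction}
Let a locally compact group $H$ act on a probability space $(\cX,\mu)$, preserving the measure, and let $H_T$ be a growing family of balls in $H$. If $B$ is a small target, thickened along the orbits, then a volume count shows that a typical piece of orbit $xH_T$ misses $B$ until the volume of $H_T$ is about $1/\mu(B)$. The shrinking target problem asks whether this is the only obstruction. Ghosh, Gorodnik and Nevo \cite{GGN13,GGN18} and Ghosh and Kelmer \cite{GK17} showed that it is, up to an $\e$ in the exponent, when the averages over $H_T$ satisfy a mean ergodic theorem with square root cancellation. For flows on hyperbolic manifolds Kelmer \cite{Kel17} obtained optimal results without this hypothesis, by estimating separately the contribution of the finitely many exceptional eigenfunctions.

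This remedy is not available when $\cX=\G\bk(H\times L)$ with $\G$ an irreducible lattice, since there may be infinitely many exceptional forms (see also \cite[Remark 1]{KY19}). Here square root cancellation amounts to temperedness of $L^2_0(\cX)$ as a representation of $H$. For forms of $\SL_2$ this is the Ramanujan--Selberg conjecture, and for larger groups it is often false. Sarnak and Xue \cite{SX91} proposed a substitute for temperedness. They conjectured that non-tempered representations occur with small multiplicity, formulated a corresponding conjecture on lattice points, and proved both for cocompact arithmetic lattices in $\SL_2(\mathbb R)$ and $\SL_2(\mathbb C)$.

In this paper we prove an adelic form of their lattice point conjecture for all anisotropic classical groups and for $\SL_n$. We use it to solve the shrinking target problem for these groups, whether or not the action is tempered.

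\subsection{The general setup}
Let $k$ be a number field, with normalized absolute values $|\cdot|_v$ and adele ring $\bA$. Let $G$ be a simply connected, absolutely almost simple $k$-group of dimension $D$. Throughout the paper we assume that one of the following holds:
\begin{itemize}
\item $G$ is anisotropic over $k$ and is classical, that is, of type $A$, $B$, $C$ or $D$ and not a triality form;
\item $G=\SL_n$.
\end{itemize}
We fix a realization of $G$ as a matrix group, put $G_v=G(k_v)$, and write $\|\cdot\|_v$ for the largest absolute value of an entry of a matrix.

Let $S$ be a nonempty finite set of places at which $G_v$ is not compact, and let $H=\prod_{v\in S}G_v$, with Haar measure $m_H$ and a good maximal compact subgroup $K$. For each $v\in S$ choose a nontrivial algebraic representation of $G_v$ with a $K$-invariant norm, and let $|h|$ be the product of the resulting operator norms. By the Cartan decomposition, the balls $H_T=\{h:|h|\le T\}$ satisfy
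$$m_H(H_T)=T^{\vartheta+o(1)}$$
for some $\vartheta>0$.

\subsection{Logarithm laws}
Let $S'$ be a nonempty finite set of places, disjoint from $S$, such that $S\cup S'$ contains the archimedean places. Put $L=\prod_{v\in S'}G_v$, let $\G\le G(k)$ be a congruence lattice in $H\times L$, and let $\cX=\G\bk (H\times L)$. Our targets are the sets $yB_r$, where $y\in\cX$ and
$$B_r=\{g\in L:\|g_v-1\|_v\le r\text{ for all }v\in S'\}.$$
The first hitting time is $\tau_r(x,y)=\inf\{|h|:h\in H,\ xh\in yB_r\}$.

\begin{thm}\label{t:loglaw}
For every $y\in\cX$ and a.e. $x\in\cX$,
$$\lim_{r\to0}\frac{\log\tau_r(x,y)}{-\log m_L(B_r)}=\frac1\vartheta .$$
\end{thm}

By duality, the dense subgroup $\G$ of $L$ approximates generic points as fast as the pigeonhole principle permits.

\begin{cor}\label{c:dioph}
For every $z\in L$ and a.e. $g\in L$, as $r\to0$,
$$\min\{|\gamma|:\gamma\in\G,\ g\in\gamma zB_r\}=m_L(B_r)^{-1/\vartheta+o(1)}.$$
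\end{cor}

For example, fix a prime $p$. For a.e. $g\in\SL_n(\mathbb R)$, the distance from $g$ to the matrices in $\SL_n(\mathbb Q)$ with denominator dividing $p^j$ is $p^{-j(\frac n{n+1}+o(1))}$.

\begin{rem}
The spectral method of \cite{GGN13} gives the optimal exponent when the action is tempered, and otherwise loses a factor which in this example is $n-1$ for $n\geq3$. For compact $L$ the corollary is the almost covering property required of golden gates. This was established for certain arithmetic subgroups of $\mathrm{PU}(n)$ with $n=2,3,4,8$ in \cite{PS18,EP22,DEP25}, using the theory of automorphic forms. A related problem, in which $L$ is replaced by its symmetric space, is studied in \cite{JK24a,FGN24}. We do not treat it here.
\end{rem}

\subsection{Lattice points near the identity}
A \emph{level} is a family $\br=(r_v)_{v\notin S}$ with $r_v\in|k_v^\times|_v$, $r_v\le1$, and $r_v=1$ for almost all $v$. For a level $\br$ and $h\in H$ put
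$$q=\prod_{v\notin S}r_v^{-1},\qquad J(h)=\prod_{v\in S}J_v(h),\qquad J_v(h)=\max_{0\le j\le D}\|\wedge^j\Ad(h_v)\|_v .$$
Fix a compact neighborhood $\Omega$ of $K$ in $H$, so that $m_H(\Omega h\Omega)\asymp J(h)$. Fix also constants $c_v\ge1$, almost all equal to $1$, and let
$$\cD(h,\br)=\{\gamma\in G(k):\ \gamma\in\Omega h\Omega,\ \ \|\gamma-1\|_v\le c_vr_v\text{ for all }v\notin S\}.$$
All our results follow from the next estimate.

\begin{thm}\label{t:count}
For every $\e>0$, uniformly in $h$ and $\br$,
$$\#\cD(h,\br)\ll_\e (qJ(h))^\e\Big(\frac{J(h)}{q^D}+J(h)^{1/2}\Big).$$
\end{thm}

The first term is the volume, and the second is the error term that temperedness would give.

\subsection{The conjectures of Sarnak and Xue}
Take now for $S$ the set of archimedean places at which $G_v$ is not compact, assuming it is nonempty. Let $\G=G(\cO_k)$. For an ideal $\fq$ let $\G(\fq)$ be the principal congruence subgroup and let $V(\fq)=[\G:\G(\fq)]$. For an irreducible unitary representation $\pi$ of $H$, let $m(\pi,\fq)$ be its multiplicity in $L^2(\G(\fq)\bk H)$, and let $p(\pi)$ be the infimum of all $p\ge2$ such that the $K$-finite matrix coefficients of $\pi$ lie in $L^p(H)$.

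\begin{thm}\label{t:SX}
For every $\e>0$ the following hold for all $\fq$.
\begin{enumerate}
\item For $T\geq 1$ we have $\#(\G(\fq)\cap H_T)\ll_\e T^{\vartheta+\e}/V(\fq)+T^{\vartheta/2+\e}$.
\item There is $\eta=\eta(\e)>0$ such that all but $O_\e(V(\fq)^{1-\eta})$ cosets of $\G(\fq)$ in $\G$ contain an element with $|\gamma|^\vartheta\le V(\fq)^{1+\e}$.
\item If $G$ is anisotropic, then $m(\pi,\fq)\ll_{\pi,\e}V(\fq)^{2/p(\pi)+\e}$ for every $\pi$.
\end{enumerate}
\end{thm}

\begin{rem}
Parts (1) and (3) are the two conjectures of \cite{SX91}, and (2) is Sarnak's optimal lifting property. The relations between them are studied by Golubev and Kamber \cite{GK23}. For $\SL_n(\mathbb Z)$ with the standard norm, (1) and (2) follow from the work of Assing, Blomer and Nelson \cite{AB24,ABN24}, based on the Kuznetsov formula, together with that of Jana and Kamber \cite{JK24b}. Forms of $\SL_2$ are treated in \cite{SX91,FHMM24}. For cohomological representations of certain unitary and orthogonal groups, multiplicity bounds have been deduced from the endoscopic classification, see \cite{MS19,EGG23}.
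\end{rem}

\begin{rem}
Suppose that $\G\bk\mathbb H^n$ is a compact arithmetic hyperbolic manifold of classical type. Then (2) says that a ball of radius $\frac{1+\e}{n-1}\log V(\fq)$ about any point of $\G(\fq)\bk\mathbb H^n$ covers all but a vanishing fraction of its volume.
\end{rem}

\subsection{The method and other groups}
Sarnak and Xue count matrices in $\SL_2$ according to their trace. We count the elements of $\cD(h,\br)$ according to their conjugacy class. In the critical range $J(h)^{1/2}=q^D$ we show that, up to factors $q^\e$, a class of dimension $2\ell$ contains at most $J(h)^{1/2}q^{-\ell}$ of them, and that at most $q^\ell$ such classes occur.

The first statement requires bounds on orbital integrals that lose only a constant at each bad prime. The general bounds in \cite{ST16} and its appendices lose a power of the prime, and Yun \cite{Yun13} has sharper bounds for regular classes in $\GL_n$. Our approach is to pass to a splitting field, where the class has a smooth model, namely a fiber of the Grothendieck--Springer family. The points over the original local field form a subvariety of bounded degree in this model, and B\'ezout's theorem bounds its volume.

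We do not prove the conjectures for every $G$. Exceptional groups and triality forms are excluded because we count the classes type by type. Isotropic groups other than $\SL_n$ are excluded because we handle non-semisimple classes only in $\SL_n$. The implied constants are ineffective, as we use the Brauer--Siegel theorem.

\section{Preliminaries}
\subsection{Notation}
We call the places in $S$ \emph{large} and all other places \emph{small}. For finite $v$ we write $\cO_v$ for the ring of integers and $p_v$ for the size of the residue field $\mathbb F_v$. Haar measure on $k_v$ gives $\cO_v$ mass one. We abbreviate $\cD=\cD(h,\br)$, $J=J(h)$ and $\Lambda=3qJ$.

Implied constants, and the exponents denoted by $c$, never depend on $h$, on $\br$, or on the conjugacy class under consideration. For quantities attached to the small places, $a_v\lesssim b_v$ means that $a_v\le c'_vb_v$ with such constants $c'_v$, almost all equal to $1$. Note that the elements of $\cD$ have height $O(\Lambda^c)$.

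If $E/k$ is finite and $w|v$ is a place of $E$, then $|\cdot|_w$ denotes the extension of $|\cdot|_v$, and $n_w=[E_w:k_v]/[E:k]$. Thus $\sum_{w|v}n_w=1$, and the product formula reads $\prod_w|a|_w^{n_w}=1$. For fixed $E$, and positive $Y_w$ almost all equal to $1$, we have the standard bound
\begin{equation}\label{e:box}
\#\{a\in E:|a|_w\le Y_w\text{ for all }w\}\ll\Big(1+\prod_wY_w^{n_w}\Big)^{[E:k]}.
\end{equation}

\subsection{The Cartan decomposition}
Fix a finite Galois extension $k_0/k$ that splits $G$, and identify $G$ over $k_0$ with a Chevalley group. Let $A$ be its maximal torus, $AU$ its Borel subgroup, $W$ its Weyl group and $\rho$ the half sum of the positive roots. At almost all places the Chevalley model agrees with the integral structure given by our matrix realization.

For a dominant weight $\lambda$ let $V_\lambda$ be the corresponding irreducible representation and $\|\cdot\|_{\lambda,w}$ the operator norm on it. If $w$ lies over a large place $v$, the Cartan projection of $h_v$ is a dominant real coweight $\nu_w$ with
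\begin{equation}\label{e:cartan}
\|h_v\|_{\lambda,w}\asymp e^{\langle\lambda,\nu_w\rangle},\qquad J_v(h)^{1/2}\asymp e^{\langle\rho,\nu_w\rangle}.
\end{equation}

We recall some standard consequences of the Cartan decomposition. Each of $J(h)$ and $|h|$ is bounded by a constant times a power of the other. For $R\ge2$ the set $\{J\le R\}$ is covered by $O(\log^cR)$ sets $\Omega h\Omega$. Uniformly in $g\in H$,
\begin{equation}\label{e:overlap}
m_H(\Omega\cap g\Omega h)\ll J(h)^{-1}.
\end{equation}
Finally, the Harish-Chandra function $\Xi$ of $H$ is symmetric and satisfies
\begin{equation}\label{e:Xi}
J^{-1/2}\ll\Xi\ll_\e J^{-1/2+\e},\qquad\int_K\Xi(g\kappa h)\,d\kappa=\Xi(g)\Xi(h).
\end{equation}

\subsection{Reduction to large levels}
Since $G(k)$ is discrete in $G(\bA)$, we always have $\#\cD\ll J$. In proving Theorem \ref{t:count} we may therefore assume that $q$ is larger than any given constant, and we do so in Sections \ref{s:class} and \ref{s:classes}.

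\begin{lem}\label{l:avoid}
Let $Z\subset A/W$ be a Zariski closed set that does not contain the identity. If $q$ is large in terms of $Z$, then no element of $\cD$ has its semisimple class in $Z$.
\end{lem}
\begin{proof}
Choose a regular class function $\varphi$ that vanishes on $Z$ and has $\varphi(1)=1$. For $\gamma\in\cD$ we have $|\varphi(\gamma)-1|_w\lesssim r_v$ at all small places. If $\varphi(\gamma)=0$, this bounds $q$.
\end{proof}

Apply the lemma to the union of the non-identity components of all intersections of kernels of roots. Let $s\in A$ be conjugate to the semisimple part of an element of $\cD$. Its centralizer $Z_G(s)$ is connected, since $G$ is simply connected, and $s$ lies in the identity component of the center of $Z_G(s)$. Hence $Z_G(s)$ is a Levi subgroup.

\section{Counting in a conjugacy class}\label{s:class}
In this section we prove the following bound.

\begin{prop}\label{p:class}
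For every conjugacy class $\cC$ of $G(\bar k)$,
$$\#(\cC\cap\cD)\ll_\e\Lambda^\e J^{1/2}q^{-\dim\cC/2}.$$
\end{prop}

We may assume that there is an element $\delta\in\cC\cap\cD$, so that $\cC$ is defined over $k$. Let $s\in A(\bar k)$ be conjugate to the semisimple part $\delta_s$. The field $k'=k_0(s)$ has bounded degree over $k$.

\subsection{A smooth model}
After conjugating $s$ by $W$, there is a standard parabolic subgroup $P=MN$, with $s$ central in $M$, such that over $k'$ the map $[g,x]\mapsto gxg^{-1}$ identifies an open $G$-orbit in
$$Y=G\times_PNs$$
with $\cC$. Indeed, if $G$ is anisotropic then $\delta$ is semisimple, and we take $M=Z_G(s)$. In this case $Ns$ is the $N$-conjugacy class of $s$, and $Y=\cC$. If $G=\SL_n$, order the distinct eigenvalues $x_1,x_2,\dots$ and attach to $x\in\cC$ the flag
$$\ker(x-x_1)\subset\ker(x-x_1)^2\subset\dots\subset\ker(x-x_1)^n\subset\ker(x-x_1)^n(x-x_2)\subset\cdots,$$
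omitting repetitions. The matrix $x$ acts by scalars on the graded pieces, so this gives an equivariant embedding of $\cC$ in $Y$. Its image is open, because the centralizer of $x$ in $\GL_n$ has dimension equal to the sum of the squares of the dimensions of the graded pieces.

Put $\ell=\dim N=\frac12\dim\cC$. Conjugation by $p\in P$ multiplies the Haar form $dn$ on $Ns$ by the determinant of $\Ad(p)$ on the Lie algebra of $N$, and $p$ acts on the tangent space of $G/P$ with the inverse determinant. So $Y$ carries a nowhere vanishing invariant top form $\omega$. In each of the charts
\begin{equation}\label{e:chart}
N^-\times N\to Y,\qquad(n^-,n)\mapsto[\dot\sigma n^-,ns]\qquad(\sigma\in W),
\end{equation}
it equals $\pm dn^-\wedge dn$. The coordinates in these charts are rational functions on $\cC$. Their degrees, and the degree of $\cC$, are bounded, since everything varies in finitely many algebraic families.

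Invariant top forms on $\cC$ are unique up to scalars, so $\omega_\cC=b\omega$ is defined over $k$ for some $b\in k'^\times$. For a place $w|v$ of $k'$ we write $\vol_w$ for the measure $|\omega|_w=|b|_w^{-1}|\omega_\cC|_v$ on $\cC(k_v)$.

\subsection{Local volumes}
The charts are defined over $k'_w$, while we integrate over $k_v$-points. The next lemma, a variant of the familiar bound for the volume of a variety by its degree (see \cite{Oes82}), shows that this costs only a constant.

\begin{lem}\label{l:bezout}
Let $F=k_v$ and let $F'/F$ have degree at most $e$. Let $Z$ be a smooth, geometrically irreducible, locally closed $F$-subvariety of a fixed affine space, of dimension $m$ and degree at most $e$. Let $x_1,\dots,x_m$ be rational functions on $Z$ given by polynomials of degree at most $e$ over $F'$. Then for all $R_j>0$,
$$\int_{\{z\in Z(F):\ |x_j(z)|\le R_j\ \forall j\}}|dx_1\wedge\dots\wedge dx_m|\ll_e\prod_jR_j,$$
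with a constant independent of $v$ and $F'$.
\end{lem}
\begin{proof}
We may assume that $R_j\in|F'^\times|$ and, after scaling $x_j$, that $R_j=1$. Let $(\xi_i)$ be a basis of the integers of $F'$ over those of $F$. In the archimedean case use the basis $1$ or $1,\sqrt{-1}$. Write $x_j=\sum_ix_{ji}\xi_i$, where the $x_{ji}$ are rational functions of bounded degree defined over $F$. On the domain of integration we have $|x_{ji}|\le1$, and
$$|dx_1\wedge\dots\wedge dx_m|\ll\sum_{i_1,\dots,i_m}|dx_{1i_1}\wedge\dots\wedge dx_{mi_m}|.$$
If a term on the right is not identically zero, then $(x_{1i_1},\dots,x_{mi_m})$ is a generically finite map, and its degree is bounded by B\'ezout's theorem. The integral of that term is at most this degree times the measure of the unit polydisc in $F^m$.
\end{proof}

At the large places we need to cover a non-convex subset of $N$ by boxes. We use the coordinates that underlie the Gindikin--Karpelevich formula.

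\begin{lem}\label{l:GK}
There are a character $\chi$ of $A$ and finitely many birational coordinate systems $z'$ on $N$ with $dz'_1\wedge\dots\wedge dz'_\ell=\pm dn$, all depending only on $P$, with the following property. If $w$ lies over a large place and $R\ge2$, then $\{n\in N(k'_w):\|ns\|_{\rho,w}\le R\}$ is covered by $O(\log^\ell R)$ sets of the form $\{|z'_j|_w\le R_j\ \forall j\}$ with $\prod_jR_j\ll R/|\chi(s)|_w$.
\end{lem}
\begin{proof}
Let $\sigma\in W$ be the element for which the roots of $N$ are the $\beta>0$ with $\sigma^{-1}\beta<0$. Take a reduced expression $\sigma=\sigma_1\cdots\sigma_\ell$, where $\sigma_j$ is the reflection in a simple root $\alpha_j$. Let $g_j(z)$ be the image of $\left(\begin{smallmatrix}z&-1\\1&0\end{smallmatrix}\right)$ in the copy of $\SL_2$ attached to $\alpha_j$. The relation $n\dot\sigma=g_1(z_1)\cdots g_\ell(z_\ell)$ defines coordinates $z$ on $N$ with $dz=\pm dn$.

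Put $\chi=\sigma\rho$ and let $\xi$ be a highest weight vector of $V_\rho$. If $\|ns\|_{\rho,w}\le R$ then
\begin{equation}\label{e:vector}
\|g_1(z_1)\cdots g_\ell(z_\ell)\xi\|_w\ll R/|\chi(s)|_w\ll R^2,
\end{equation}
where the last step uses that $\chi(s)^{-1}$ is an eigenvalue of $ns$ on $V_\rho$.

We write inductively $g_1(z_1)\cdots g_j(z_j)=\kappa_jb_j$, with $\kappa_j$ bounded and $b_j\in a_jU$, $a_j\in A$, starting from $\kappa_0=b_0=1$. We have $b_{j-1}g_j(z_j)=g_j(y_j)b'$, where $b'\in\sigma_j(a_{j-1})U$ and
$$y_j=\alpha_j(a_{j-1})z'_j,\qquad z_j'=z_j+(\text{a regular function of }b_{j-1}).$$
If $|y_j|_w\le1$ we absorb $g_j(y_j)$ in $\kappa_j$, and $a_j=\sigma_j(a_{j-1})$. Otherwise we use
$$\begin{pmatrix}y&-1\\1&0\end{pmatrix}=\begin{pmatrix}1&0\\y^{-1}&1\end{pmatrix}\begin{pmatrix}y&-1\\0&y^{-1}\end{pmatrix}$$
and absorb the first factor, so that $a_j=\alpha_j^\vee(y_j)\sigma_j(a_{j-1})$. For each of the $2^\ell$ sequences of alternatives, $z'_j-z_j$ is a rational function of $z_1,\dots,z_{j-1}$. Hence $dz'=dz$.

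Put $Y_j=\max(1,|y_j|_w)$ and $R_j=Y_j/|\alpha_j(a_{j-1})|_w$. Then $|z'_j|_w\le R_j$, and $R_j$ is a fixed Laurent monomial in $Y_1,\dots,Y_j$. Since $\sigma_j\rho=\rho-\alpha_j$ and $\langle\rho,\alpha_j^\vee\rangle=1$, we have $|\rho(a_j)|_w=R_j|\rho(a_{j-1})|_w$. Therefore the left side of \eqref{e:vector} is comparable to
$$|\rho(a_\ell)|_w=\prod_jR_j=\prod_jY_j^{\langle\rho,\,\sigma_\ell\cdots\sigma_{j+1}\alpha_j^\vee\rangle}.$$
The exponents are positive integers because the expression is reduced, so $1\le Y_j\ll R^2$. It remains to split the range of each $Y_j$ dyadically.
\end{proof}

\begin{lem}\label{l:local}
Let $w|v$ be a place of $k'$.
\begin{enumerate}
\item If $v$ is large, then $\vol_w\{x\in\cC(k_v):J_v(x)\ll J_v(h)\}\ll_\e\Lambda^\e J_v(h)^{1/2}/|\chi(s)|_w$.
\item If $v$ is small, then $\vol_w\{x\in\cC(k_v):\|x-1\|_v\lesssim r_v\}\ll r_v^\ell$, uniformly in $v$.
\end{enumerate}
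\end{lem}
\begin{proof}
Every point of $(G/P)(k'_w)$ has the form $\dot\sigma n^-P$ with $n^-$ integral if $w$ is finite, and with $n^-$ bounded if $w$ is archimedean. We may therefore work in one chart \eqref{e:chart} with $n^-$ restricted in this way. There $ns$ is conjugate to $x$ by a bounded element, and by an integral one at almost all places. In case (1) we get $\|ns\|_{\rho,w}\ll J_v(h)^{1/2}$, and we apply Lemma \ref{l:bezout} to each of the sets given by Lemma \ref{l:GK}. In case (2) we get $\|ns-1\|_w\lesssim r_v$. The coordinates of $n$ are then $\lesssim r_v$, and Lemma \ref{l:bezout} applies directly.
\end{proof}

\subsection{Good places}
Put $\tG=G$ if $G$ is anisotropic and $\tG=\GL_n$ if $G=\SL_n$. The centralizer $I$ of $\delta$ in $\tG$ is connected, and it is unimodular because $\cC$ has an invariant top form. Let $X$ and $X_0$ be the Galois modules of characters of $I$ and $\tG$. Put $\lambda_v=L_v(1,X_0)/L_v(1,X)$ for finite $v$, and $\lambda_v=1$ otherwise. Thus $\lambda_v=1+O(1/p_v)$ at the finite places.

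Call $v$ \emph{good} if it lies outside a fixed, sufficiently large, finite set of places, if $r_v=1$, and if for every root $\alpha$ and every $w|v$ the number $\alpha(s)-1$ is zero or a unit at $w$. The other places are \emph{bad}. Since $s$ has height $O(\Lambda^c)$,
\begin{equation}\label{e:bad}
\prod_{v\text{ bad and finite}}p_v\ll\Lambda^c .
\end{equation}
For good $v$ let $\cC_v=\cC(k_v)\cap G(\cO_v)$. If $G$ is anisotropic put $\cC^0_v=\cC_v$. If $G=\SL_n$, let $\cC_v^0$ consist of the elements of $\cC_v$ whose reduction has Jordan blocks of the same sizes as $\delta$.

\begin{lem}\label{l:good}
If $v$ is good then $X$ is unramified at $v$, and for every $w|v$
$$\vol_w(\cC_v)\le1+O(p_v^{-1}),\qquad\lambda_v\vol_w(\cC^0_v)\le1+O(p_v^{-2}).$$
\end{lem}
\begin{proof}
The scheme $Y$ is smooth over $\cO_w$, and $\omega$ generates its canonical sheaf. Put $P_0=P\cap Z_G(s)$ and $N_0=N\cap Z_G(s)$. As the nonzero numbers $\alpha(s)-1$ are units, conjugation gives an isomorphism $N\times_{N_0}N_0s\to Ns$ over $\cO_w$. Hence $Y\cong G\times_{P_0}N_0s$.

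We claim that $Y$ has a smooth form $Y_v$ over $\cO_v$ with $\cC_v\subset Y_v(\cO_v)$. If $G$ is anisotropic then $Y=G/M$. By \cite[Proposition 7.1]{Kot86}, the group $I$ is unramified at $v$, its intersection with $G(\cO_v)$ is hyperspecial, and $\cC_v$ is a single $G(\cO_v)$-orbit. So we can take $Y_v=G/I$.

If $G=\SL_n$, the distinct eigenvalues remain distinct modulo $v$. The semisimple part of any $x\in\cC_v$ is thus an integral polynomial in $x$, and it makes $\cO_v^n$ a module over a product of unramified extensions $\cO_i$ of $\cO_v$. Let $P_1\le\prod_i\GL_{m_i}(\cO_i)$ be the stabilizer of the flags of saturated kernels of the powers of $\delta-\delta_s$, and let $N_1$ be its unipotent radical. Then $Y_v=\GL_n\times_{P_1}N_1\delta_s$ is the required form.

It follows that $\vol_w(\cC_v)\le p_v^{-2\ell}\#Y_v(\mathbb F_v)$. Also $\vol_w(\cC_v^0)\le p_v^{-2\ell}\#\tG(\mathbb F_v)/\#\bar I(\mathbb F_v)$, where $\bar I$ is the stabilizer of a point in the open orbit of the special fiber. This is a connected group with character module $X$. By the usual order formulas, a connected linear $\mathbb F_v$-group of bounded dimension $d$ with character module $X'$ has $p_v^dL_v(1,X')^{-1}(1+O(p_v^{-2}))$ points. Together with Lang's theorem this gives both estimates.
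\end{proof}

\subsection{The global count}
We now combine the local bounds by the unfolding argument behind Siegel's mass formula.

\begin{proof}[Proof of Proposition \ref{p:class}]
We use Tamagawa measures throughout. Fix a compact neighborhood $\cU=\prod\cU_v$ of the identity in $\tG(\bA)$ with $\cU\cU^{-1}\cap\tG(k)=\{1\}$. We may assume that $\cU_v=\tG(\cO_v)$ for good $v$.

The $\cU$-conjugates of the elements of $\cC\cap\cD$ lie in a product $\prod_v\cC'_v$, defined as follows. For bad $v$ we let $\cC'_v$ be the set in Lemma \ref{l:local}. For good $v$ we let $\cC'_v=\cC_v$ if $p_v\le\Lambda^c$, and $\cC'_v=\cC^0_v$ otherwise. To justify the last choice for $\SL_n$, note that the Jordan type of $\gamma$ is determined by the ranks of the matrices $f(\gamma)^j$, where $f$ is an irreducible factor of the characteristic polynomial and $j\le n$. The nonzero minors of these matrices have height $O(\Lambda^c)$, so they are units at $v$ once $p_v$ exceeds a fixed power of $\Lambda$.

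Let $\gamma_i^{-1}\delta\gamma_i$ be the distinct elements of $\cD$ in the $\tG(k)$-orbit of $\delta$. The sets $\gamma_i\cU$ embed disjointly in $I(k)\bk\tG(\bA)$, so their number is proportional to the measure of their union. Project this union to $I(\bA)\bk\tG(\bA)$, which is the $\tG(\bA)$-orbit of $\delta$. The image lies in $\prod\cC'_v$, and we need to bound the measures of the fibers.

If $G$ is anisotropic then so is $I$, and each fiber has measure at most the Tamagawa number $\Tam(I)$. The $G(\bA)$-orbit of $\delta$ contains at most $\#\ker^1(k,I)$ orbits of $G(k)$ in $\cC(k)$, where $\ker^1$ is the set of everywhere locally trivial classes in $H^1$. By \cite{San81,Kot88}, the number $\Tam(I)$ is invariant under inner twists and
$$\Tam(I)\cdot\#\ker^1(k,I)=\#\mathrm{Pic}(I).$$
The right side is bounded, since it depends only on the root datum of $I$ with its Galois action, and this action factors through the automorphism group of the root system of $G$.

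If $G=\SL_n$ then $\cC(k)$ is a single $\tG(k)$-orbit. The group $I$ is an extension of a product of general linear groups over number fields by a unipotent group, so $\Tam(I)=1$. For the fiber through a point of $\gamma_i\cU$ we may replace $\delta$ by $\gamma_i^{-1}\delta\gamma_i$. The fiber then consists of classes of elements $y\in I(\bA)\cap\tG(k)\cU\cU^{-1}$. Let $F$ be the kernel or the image of $f(\delta)^j$, with Pl\"ucker vector $\xi$. The adelic norm of $\xi$ is $O(\Lambda^c)$, and that of $y^{-1}\xi=\det(y|F)^{-1}\xi$ is bounded below. So $|\det(y|F)|_\bA\ll\Lambda^c$. The product of the determinants on the kernel and on the image is $\det y$, and $|\det y|_\bA\asymp1$. Hence $\log|\det(y|F)|_\bA=O(\log\Lambda)$. Now the determinant on $\ker f(\delta)^j$ is $\prod_i\chi_{f,i}^{\min(i,j)}$, where $\chi_{f,i}$ is the basic $k$-character of $I$ attached to the Jordan blocks of size $i$. These determinants therefore generate the group of $k$-characters of $I$, and the fiber has measure $O(\log^n\Lambda)$.

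In both cases, summing over the $\tG(\bA)$-orbits, which are disjoint, we obtain
$$\#(\cC\cap\cD)\ll\Lambda^\e\,|L^*(1,X)|\prod_v\lambda_v|\omega_\cC|_v(\cC'_v).$$
Here $L^*(1,X)$ is the leading coefficient at $1$ of the Artin $L$-function, which enters through the normalization of Tamagawa measure on $I(\bA)$. The splitting field of $X$ has bounded degree and, by \eqref{e:bad}, discriminant $O(\Lambda^c)$. Artin induction and the Brauer--Siegel theorem give $|L^*(1,X)|\ll\Lambda^\e$. By the product formula for $b$ and for $\chi(s)$,
$$\prod_v\lambda_v|\omega_\cC|_v(\cC'_v)=\prod_v\lambda_v\prod_{w|v}\big(|\chi(s)|_w\vol_w(\cC'_v)\big)^{n_w}.$$
At the small places $|\chi(s)|_w\lesssim1$. By Lemma \ref{l:good} the good places contribute $O(\log^c\Lambda)$. By \eqref{e:bad}, a constant raised to the number of bad places is $O(\Lambda^\e)$. So by Lemma \ref{l:local} the bad places contribute $O(\Lambda^\e J^{1/2}q^{-\ell})$.
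\end{proof}

\section{Counting conjugacy classes}\label{s:classes}
Define $Q\ge q$ by $Q^D=\max(q^D,J^{1/2})$. We say that a semisimple class of $G(\bar k)$ \emph{occurs} if it contains the semisimple part of an element of $\cD$.

\begin{prop}\label{p:classes}
The number of semisimple classes of dimension $2\ell$ that occur is $O_\e\big(\Lambda^\e(Q/q)^Dq^\ell\big)$.
\end{prop}

\subsection{Size and precision}
Let $\varphi_1,\dots,\varphi_p$ be $k$-valued functions on a set of classes. We say that $\varphi_j$ has \emph{size} $a_j$ if $|\varphi_j|_w\le Y_w$ at the large places, for some numbers $Y_w$ with $\prod Y_w^{n_w}\ll Q^{a_j}$. We say that it has \emph{precision} $b_j$ if, whenever $\varphi_1,\dots,\varphi_{j-1}$ agree on two classes, the two values of $\varphi_j$ differ by $\lesssim r_v^{b_j}$ at the small places. If $a_j\ge b_j$ for all $j$ and $\sum a_j\le D$, then by \eqref{e:box} the number of values of $(\varphi_1,\dots,\varphi_p)$ is
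\begin{equation}\label{e:excess}
\ll\prod_j\big(1+Q^{a_j}q^{-b_j}\big)\ll(Q/q)^Dq^{\sum(a_j-b_j)}.
\end{equation}
We call $\sum(a_j-b_j)$ the \emph{excess}. Our task is to find functions with excess at most $\ell$ that determine the class up to boundedly many choices.

For outer forms we need \eqref{e:excess} also for functions with values in a quadratic extension $E=k(\zeta)$, where $\bar\zeta=-\zeta$. It holds under two further conditions:
\begin{itemize}
\item the differences of values lie in a $k$-subspace $V\subset E^p$ with $V\cap\zeta V=0$;
\item the precisions follow from bounds for fixed linear forms in these differences.
\end{itemize}
Indeed, let $\mathcal A$ be the set of values. Then $\mathcal A+\zeta\mathcal A$ has $(\#\mathcal A)^2$ elements and the same sizes and precisions, and we apply \eqref{e:box} over $E$.

\subsection{Type $A$}
\begin{lem}\label{l:concave}
Let $t_0,\dots,t_m$ be a concave sequence with $t_0=t_m=0$, and let $a_1\le\dots\le a_{m-1}$ be the numbers $t_1,\dots,t_{m-1}$ in increasing order. Then $a_j\ge\frac{j+1}{m^2-1}\sum_it_i$.
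\end{lem}
\begin{proof}
We may assume that $a_j=1$. The indices with $t_i>1$ form an interval, so there are $b,b'\ge0$ with $b+b'=j$ such that $t_i\le1$ for $i\le b$ and for $i\ge m-b'$. By concavity,
$$t_{b+i}\le1+\min\big(i/b,(m-j-i)/b'\big)\qquad(0<i<m-j),$$
where a fraction with denominator zero is read as $\infty$. The sum of these minima is at most the corresponding integral, which is $(m-j)^2/2j$. Hence
$$\sum_it_i\le m-1+\frac{(m-j)^2}{2j}\le m-1+\frac{(m-1)(m-j)}{j+1}=\frac{m^2-1}{j+1}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:classes} in type $A_{n-1}$]
Here $D=n^2-1$. Let $E=k$ for an inner form, and let $E$ be the associated quadratic extension for an outer form. Consider the classes that have exactly $m$ distinct eigenvalues $x_1,\dots,x_m$ in the standard representation. We may assume that $m\ge2$. Counting pairs of unequal eigenvalues gives
$$\ell\ge\sum_{j=1}^{m-1}(n-j).$$
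The polynomial $f(z)=\prod(z-x_i)\in E[z]$ determines the class up to boundedly many choices. Divide the classes into $O(\log^c\Lambda)$ families, in each of which the ordered absolute values of the roots of $f$ at every large place of $E$ are fixed up to a factor $2$. At the small places $|x_i^{\pm1}|_w\lesssim1$. By the product formula and \eqref{e:box}, the constant term $f(0)$ takes $O(1)$ values in a family, so we may fix it as well.

Choose one $f$ in the family. Let $Y_{j,w}$ be the product of the $j$ largest numbers $|x_i|_w$, and define $t_j$ by $Q^{t_j}=\prod_wY_{j,w}^{n_w}$, the product being over all places of $E$. The sequence $t_j$ is concave, $t_0=t_m=0$, and throughout the family the coefficient of $z^{m-j}$ has size $t_j$. Moreover,
$$\sum_jt_j=\frac12\sum_wn_w\sum_{i<i'}\big|\log_Q|x_i/x_{i'}|_w\big|.$$
Consider the same expression formed with all $n$ eigenvalues, counted with multiplicity. It is the logarithm of the product of the spectral radii on $V_\rho$, so by \eqref{e:cartan} it is at most $D+O(1/\log Q)$. By the triangle inequality, each of the $n-m$ additional eigenvalues contributes to it at least $\frac1{m-1}\sum t_j$. Thus
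$$\sum_jt_j\le\frac{m-1}{n-1}D+O(1/\log Q)=(m-1)(n+1)+O(1/\log Q).$$
We may arrange that $\sum t_j=(m-1)(n+1)$, either by multiplying the $t_j$ by $1-O(1/\log Q)$ or by adding a positive constant to $t_1,\dots,t_{m-1}$.

List the $m-1$ middle coefficients of $f$ in order of increasing size. By Lemma \ref{l:concave}, the size of the $j$th is at least $j+1$. We claim that it has precision $j+1$. Since $|x_i-1|_w\lesssim r_v$, the $i$th Taylor coefficient of $f$ at $1$ is $\lesssim r_v^{m-i}$. If two polynomials in the family share the first $j-1$ coefficients on our list, their difference is a combination of $m-j$ given monomials. A nonzero such combination cannot vanish to order $m-j$ at $1$. Its coefficients are therefore fixed linear forms in its Taylor coefficients of order less than $m-j$, and these are $\lesssim r_v^{j+1}$.

For an outer form we have $\bar f(z)=z^mf(1/z)/f(0)$. With $f(0)$ fixed, this equation defines a subspace $V$ with $V\cap\zeta V=0$. So \eqref{e:excess} applies in all cases, and the excess is
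$$(m-1)(n+1)-\sum_{j=1}^{m-1}(j+1)=\sum_{j=1}^{m-1}(n-j)\le\ell.\qedhere$$
\end{proof}

\subsection{Types $B$, $C$ and $D$}
Let $m$ now be the absolute rank. We may assume that $m\ge2$, and that $m\ge4$ in type $D$. The eigenvalues in the standard representation are $x_1^{\pm1},\dots,x_m^{\pm1}$, together with $1$ in type $B$. By Lemma \ref{l:avoid} we may assume that none of them is $-1$. Put $y_i=x_i+x_i^{-1}-2$ and let $e_j\in k$ be the elementary symmetric functions of the $y_i$. At the small places $|e_j|_v\lesssim r_v^{2j}$.

In types $B$ and $D$ we also use the character $\psi\in k$ of the full spin representation. It satisfies
\begin{equation}\label{e:spin}
\psi^2=\prod_i(y_i+4)=4^m+4^{m-1}e_1+\dots+e_m .
\end{equation}
A class function has zero differential at the identity, so $\psi$ has precision $2$. By \eqref{e:spin}, the function $e_j$ has precision $2j+2$ when it is listed after $\psi,e_1,\dots,e_{j-1}$.

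Suppose that $m_0$ of the $y_i$ vanish, and that the others take $d$ distinct values with multiplicities $m_1,\dots,m_d$. We fix these numbers, and may assume that $d\ge1$. Counting the roots that are trivial on the class gives
\begin{equation}\label{e:ell}
\ell=\begin{cases}m^2-m_0^2-\sum_{i\ge1}\binom{m_i}2&\text{in types $B$ and $C$},\\ m(m-1)-m_0(m_0-1)-\sum_{i\ge1}\binom{m_i}2&\text{in type $D$}.\end{cases}
\end{equation}

\begin{lem}\label{l:finite}
Each of the following lists determines an occurring class, with the given multiplicities, up to boundedly many choices:
\begin{enumerate}
\item $e_1,\dots,e_d$;
\item $\psi,e_1,\dots,e_{d-1}$, in types $B$ and $D$;
\item $\psi,e_m,e_1,\dots,e_{d-2}$, in type $D$ when $m_0=0$ and $d\ge2$.
\end{enumerate}
\end{lem}
\begin{proof}
Replace $\psi$ by $\psi^2$, and regard each list as a polynomial map in the $d$ distinct nonzero values $y_1,\dots,y_d$. The number of isolated points in a fiber is bounded, and the points that are not isolated in their fibers form a closed set. By Lemma \ref{l:avoid} it is enough to show that the origin is isolated in its fiber.

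If $e_1=\dots=e_d=0$ then $\sum m_iy_i^j=0$ for $1\le j\le d$. As the $m_i$ are positive, the Vandermonde determinant shows that all $y_i$ vanish. This proves (1). It also shows that $e_1=\dots=e_{d-1}=0$ defines a finite union of lines, on each of which $e_d$ is not identically zero. By \eqref{e:spin}, $\psi^2$ is not constant on these lines, which proves (2). In (3) the equation $e_m=0$ forces one of the variables to vanish, and we apply the argument for (2) to the remaining ones.
\end{proof}

Write the Cartan projection of $h_v$ in the usual coordinates as $(\nu_{1,v},\dots,\nu_{m,v})$, and put
$$t_j=\frac1{\log Q}\sum_{v\in S}\big(|\nu_{1,v}|+\dots+|\nu_{j,v}|\big).$$
This sequence is concave and nondecreasing, with $t_0=0$. The function $e_j$ has size $t_j$, and $\psi$ has size $t_m/2$. Our upper bounds remain valid if we increase $\nu_{1,v}$ at one place, or multiply all the $\nu_{i,v}$ by $1-O(1/\log Q)$. By \eqref{e:cartan} we may therefore assume that
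\begin{equation}\label{e:norm}
\begin{aligned}
t_1+\dots+t_{m-1}+t_m/2&=D=m(2m+1)&&\text{in type }B,\\
t_1+\dots+t_m&=D=m(2m+1)&&\text{in type }C,\\
t_1+\dots+t_{m-1}&=D=m(2m-1)&&\text{in type }D.
\end{aligned}
\end{equation}

We need two consequences of concavity. In types $B$ and $D$, inserting $t_i\le t_j\max(1,i/j)$ in \eqref{e:norm} gives $2jD\le t_j(D/2+j^2-j)$ for $j\le m-1$. Since $j(j+1)\le D/2$, this implies
\begin{equation}\label{e:lower}
t_j\ge2j+2\qquad(1\le j\le m-1).
\end{equation}
Next, the average of $t_1,\dots,t_{p-1}$ is at least $t_p/2$. Since the sequence is nondecreasing, it follows that
\begin{equation}\label{e:avg}
t_p/2+t_1+\dots+t_{d-1}\le\frac dp\big(t_p/2+t_1+\dots+t_{p-1}\big)\qquad(1\le d\le p\le m).
\end{equation}

\begin{proof}[Proof of Proposition \ref{p:classes} in types $B$ and $C$]
By \eqref{e:ell} we have $\ell\ge m^2-(m-d)^2$. In type $C$ use the list $e_1,\dots,e_d$, noting that $t_j\ge jt_m/m\ge2j$. In type $B$ use the list $\psi,e_1,\dots,e_{d-1}$ together with \eqref{e:lower}, which also gives $t_m/2\ge2$. In both cases the precisions are $2,4,\dots,2d$. The sizes add up to at most $d(2m+1)$, by monotonicity in type $C$ and by \eqref{e:avg} in type $B$. So the excess is at most
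$$d(2m+1)-d(d+1)=m^2-(m-d)^2\le\ell.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:classes} in type $D$]
Let $\psi_\pm$ be the half-spin characters, so that
$$\psi_++\psi_-=\psi,\qquad(\psi_+-\psi_-)^2=e_m.$$
They have sizes $a_\pm\ge t_{m-2}/2$ with $a_++a_-=t_{m-1}$, and we label them so that $a_-\le a_+$. The list $\psi_-,\psi_+$ has precisions $2$ and $m$. By \eqref{e:lower} we have $a_-\ge2$ and $a_+\ge m$. For an outer form, $\psi_\pm$ are conjugate elements of a fixed quadratic extension, and the quadratic version of \eqref{e:excess} applies to this pair. There are three cases.

First let $m_0\ge1$, so that $d\le m-1$. Then $\psi=2\psi_-$ has size $t_{m-1}/2$, and we use the list $\psi,e_1,\dots,e_{d-1}$. By \eqref{e:avg} with $p=m-1$, the sizes add up to at most
$$\frac d{m-1}(D-t_{m-1}/2)\le\frac d{m-1}(D-m)=2md.$$
So the excess is at most $2md-d(d+1)=m(m-1)-(m-d)(m-d-1)$. By \eqref{e:ell} this is at most $\ell$.

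Next let $m_0=0$ and $d\ge2$. We use the list $\psi_-,\psi_+,e_1,\dots,e_{d-2}$. The average of $t_1,\dots,t_{m-2}$ is at least $t_{m-1}/2$, and hence at least $D/m=2m-1$. The sizes therefore add up to
$$D-(t_{d-1}+\dots+t_{m-2})\le d(2m-1).$$
The precisions add up to $m+d(d-1)$, so the excess is at most $m(m-1)-(m-d)^2$. On the other hand, \eqref{e:ell} gives $\ell\ge m(m-1)-\binom{m-d+1}2$, which is at least as large.

Finally let $m_0=0$ and $d=1$, so that $\ell=\binom m2$. The class is determined, up to boundedly many choices, by $e_1$, and also by the pair $\psi_-,\psi_+$. By concavity $t_1+t_{m-1}\le2D/(m-1)\le4m+4$. The excesses of the two lists add up to $t_1+t_{m-1}-m-4\le3m$, so one of them is at most $3m/2\le\binom m2$.
\end{proof}

\subsection{Proof of Theorem \ref{t:count}}
A semisimple class of dimension $2\ell$ is the semisimple part of boundedly many conjugacy classes, and each of these has dimension at least $2\ell$. Propositions \ref{p:class} and \ref{p:classes} give
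$$\#\cD\ll\Lambda^\e\sum_{\ell\le D}(Q/q)^Dq^\ell\cdot J^{1/2}q^{-\ell}\ll\Lambda^\e\max\big(J^{1/2},Jq^{-D}\big),$$
as required.\qed

\section{Application to shrinking targets}
In this section we work on $\cX_\bA=G(k)\bk G(\bA)$ with its invariant probability measure $\mu$. Fix $y\in G(\bA)$, on which the implied constants may now depend. For an arbitrary level $\br$, let $B\subset\cX_\bA$ be the image of $y\cW$, where
$$\cW=\Omega\times\prod_{v\notin S}\{g\in G_v:\|g-1\|_v\le r_v\}.$$
The sets $\cW$ lie in a fixed compact set, so they project with bounded multiplicity, and $\mu(B)\asymp q^{-D}$.

\subsection{Decay of correlations}
The correlations of $B$ satisfy essentially the upper bound that would follow from temperedness.

\begin{prop}\label{p:corr}
For all $h\in H$,
$$\mu(B\cap Bh)\ll_\e(qJ(h))^\e\big(\mu(B)^2+\Xi(h)\mu(B)\big).$$
\end{prop}
\begin{proof}
The left side is at most the sum, over $\gamma\in G(k)$, of the Haar measures of the sets $y\cW\cap\gamma y\cW h$. By \eqref{e:overlap} each term is $O(q^{-D}J(h)^{-1})$. A term vanishes unless $\gamma\in y\cW h^{-1}\cW^{-1}y^{-1}$. Such $\gamma$ belong to $\cD(h^{-1},\br)$, provided that $\Omega$ and the $c_v$ are enlarged in terms of $y$. The result now follows from Theorem \ref{t:count} and \eqref{e:Xi}.
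\end{proof}

\subsection{Orbits missing the target}
Proposition \ref{p:corr} shows that a set of measure $q^{-o(1)}$ reaches $B$ in the optimal time. As in \cite{GK23}, any spectral gap then suffices to reach almost everything.

\begin{prop}\label{p:miss}
For every $\e>0$ there is $\eta>0$ such that, for $T\ge q^{D/\vartheta+\e}$,
$$\mu\{x:xH_T\cap B=\emptyset\}\ll_\e q^{-\eta}.$$
\end{prop}
\begin{proof}
Put $T_0=q^{D/\vartheta}$ and $F(x)=\int_{H_{T_0}}1_B(xh)\,dh$. Then $\int F\,d\mu=\mu(B)m_H(H_{T_0})=q^{o(1)}$. Since $H_{T_0}$ is $K$-invariant, \eqref{e:Xi} and the Cauchy--Schwarz inequality give
$$\int_{H_{T_0}}\int_{H_{T_0}}\Xi(g^{-1}h)\,dg\,dh=\Big(\int_{H_{T_0}}\Xi\Big)^2\le m_H(H_{T_0})\int_{H_{T_0}}\Xi^2\le q^{o(1)}m_H(H_{T_0}).$$
By Proposition \ref{p:corr} we get $\int F^2d\mu\le q^{o(1)}$. Hence the set $E=\{F>0\}$ has measure $q^{-o(1)}$.

By strong approximation and Clozel's theorem \cite{Clo03}, the representation of $H$ on $L^2_0(\cX_\bA)$ has no almost invariant vectors. So there is a probability measure $\beta$, supported in some $H_R$ with $R>1$, which acts on this space with norm $\theta<1$. Put $j=\lfloor\e\log q/\log R\rfloor$. Since $H_R^jH_{T_0}\subset H_T$, the function $\beta^j1_E$ vanishes at every $x$ with $xH_T\cap B=\emptyset$. The measure of the set of these $x$ is therefore at most
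$$\mu(E)^{-2}\|\beta^j1_E-\mu(E)\|_2^2\le\theta^{2j}/\mu(E)\ll q^{-\eta}.\qedhere$$
\end{proof}

\subsection{Logarithm laws}
\begin{proof}[Proof of Theorem \ref{t:loglaw}]
Write $b_r=m_L(B_r)$. Since $b_{r/2}\asymp b_r$ and $\tau_r$ is monotone, it is enough to consider $r=2^{-j}$. The set $\{x:\tau_r(x,y)<T\}$ is contained in $yB_rH_T^{-1}$, which has measure $O(b_rm_H(H_T))$. For $T=b_r^{-1/\vartheta+\e}$ these measures are summable in $j$, and the Borel--Cantelli lemma gives the lower bound.

For the upper bound, strong approximation identifies $\cX$ with $\cX_\bA/K'$, where $K'$ is a compact open subgroup of the group of adelic points away from $S\cup S'$. Fix $r_v$ for $v\notin S\cup S'$ so that the corresponding factor of $\cW$ lies in $K'$. For $v\in S'$ let $r_v$ be the largest element of $|k_v^\times|_v$ not exceeding $r$. Then $q^{-D}\asymp b_r$. If $xH_T$ meets $B$, then the images of $x$ and $y$ in $\cX$ satisfy $\tau_r(x,y)\ll T$. By Proposition \ref{p:miss}, we thus have $\tau_r(x,y)\ll b_r^{-1/\vartheta-\e}$ outside a set of measure $O(b_r^\eta)$, for some $\eta>0$. These measures are again summable.
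\end{proof}

\begin{proof}[Proof of Corollary \ref{c:dioph}]
Take $y=\G(1,z)$ and $x=\G(h_0,g)$ with $h_0\in\Omega$. Then $xh\in yB_r$ if and only if there is $\gamma\in\G$ with $\gamma=h_0h$ in $H$ and $g\in\gamma zB_r$ in $L$. Since $|h_0h|\asymp|h|$, the result follows from Theorem \ref{t:loglaw} and Fubini's theorem.
\end{proof}

\section{Congruence covers}
We conclude with the proof of Theorem \ref{t:SX}. We use the level with $r_v=|\fq|_v$ at the finite places and $r_v=1$ at the small archimedean places. By strong approximation, the cosets of $\G(\fq)$ in $\G$ correspond to those of the principal congruence subgroup $K_f(\fq)$ in $K_f=\prod_{v<\infty}G(\cO_v)$. In particular $V=V(\fq)\asymp q^D$.

\begin{proof}[Proof of parts (1) and (2)]
Cover $H_T$ by $O(\log^c(2+T))$ sets $\Omega h\Omega$ with $J(h)\ll T^{\vartheta+\e}$, and apply Theorem \ref{t:count}. This gives (1) with an extra factor $q^\e$. If $\G(\fq)\cap H_T$ contains some $\gamma\ne1$, then the product formula for a nonzero entry of $\gamma-1$ gives $q\ll T^c$. So the extra factor can be absorbed.

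For (2) we apply Proposition \ref{p:miss} with $y=1$ and $T=q^{D/\vartheta+\e}$. Suppose that $x\in G(\bA)$ has its $H$-component in $\Omega$ and its finite component in a coset $gK_f(\fq)\subset K_f$. If $xH_T$ meets $G(k)\cW$, then this coset contains an element $\gamma\in\G$ with $|\gamma|\ll T$. The points $x$ in question lie in a fixed compact set, and each coset accounts for measure $\asymp1/V$. Hence at most $O(Vq^{-\eta})$ cosets contain no such element. As $\e$ is arbitrary, (2) follows.
\end{proof}

\begin{proof}[Proof of part (3)]
We follow the argument given for rank one in \cite{SX91}. Let $\phi(g)=\langle\pi(g)u,u'\rangle$ be a $K$-finite matrix coefficient. Choose $f_1,f_2\in C_c(H)$ with $\pi(f_2)u=u$ and $\pi(f_1)^*u'=u'$. We may assume that $\Omega$ is bi-$K$-invariant and contains their supports. For $g\in H$ with $J(g)\asymp V$, put $f=f_1*\delta_g*f_2$, where $\delta_g$ is the point mass at $g$.

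We have $\|\pi(f)\|\gg|\phi(g)|$, and \eqref{e:overlap} gives $|f|\ll V^{-1}1_{\Omega g\Omega}$. Matrix coefficients of $K$-invariant unit vectors in $L^2(H)$ are bounded by $\Xi$, see \cite{CHH88}. Hence $|f*f^*|\ll V^{-1}\Xi$, and $f*f^*$ is supported where $J\ll V^2$. Computing the Hilbert--Schmidt norm of $f$ on $L^2(\G(\fq)\bk H)$, we get
$$m(\pi,\fq)|\phi(g)|^2\ll\int_{\G(\fq)\bk H}\sum_{\gamma\in\G(\fq)}|f*f^*|(x^{-1}\gamma x)\,dx\ll\sum_{\substack{\gamma\in\G(\fq)\\J(\gamma)\ll V^2}}\Xi(\gamma)\ll V^\e.$$
The second step uses that $\G(\fq)$ is normal in the cocompact lattice $\G$. The third follows from Theorem \ref{t:count} and \eqref{e:Xi}. Taking $g=1$ instead, the same computation gives $m(\pi,\fq)\ll V$, which settles the case $p(\pi)=2$.

Now let $2<p<p(\pi)$. It remains to find $\phi$ such that, for every large $V$, there is $g$ with $J(g)\asymp V$ and $|\phi(g)|\gg V^{-1/p}$. On the open positive Weyl chamber of $H$, the $K$-finite coefficients have convergent expansions
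$$\phi(\exp Z)=\sum_\lambda P_\lambda(Z)e^{\lambda(Z)}$$
with nonzero polynomials $P_\lambda$. By the $L^p$ criterion of Casselman and Mili\v ci\'c \cite{CM82}, since $p<p(\pi)$, some $\phi$ has an exponent with $\mathrm{Re}\,\lambda(Z)>-\frac2p\rho_H(Z)$ for all $Z$ in a nonempty open subset of the chamber. Here $\rho_H$ is the half sum of the positive roots of $H$, counted with multiplicity. Choose $Z$ in this subset such that the numbers $\lambda(Z)$ are distinct and no $P_\lambda$ vanishes identically on $\mathbb RZ$. Then, as $t\to\infty$,
$$\phi(\exp tZ)=t^be^{at}\big(\Psi(t)+o(1)\big),$$
where $b\ge0$, $a>-\frac2p\rho_H(Z)$, and $\Psi$ is a nonzero trigonometric polynomial. The function $|\Psi|$ is bounded below on a set of $t$ with bounded gaps. Since $J(\exp tZ)\asymp e^{2t\rho_H(Z)}$, we can take $g=\exp tZ$ for a suitable $t$. Thus $m(\pi,\fq)\ll V^{2/p+\e}$, and letting $p$ tend to $p(\pi)$ completes the proof.
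\end{proof}

\begin{thebibliography}{FHMM24}
\bibitem[AB24]{AB24} E.~Assing and V.~Blomer. The density conjecture for principal congruence subgroups. \emph{Duke Math. J.}, 173, 2024.

\bibitem[ABN24]{ABN24} E.~Assing, V.~Blomer, and P.~D. Nelson. Local analysis of the Kuznetsov formula and the density conjecture. Preprint, 2024.

\bibitem[CM82]{CM82} W.~Casselman and D.~Mili\v ci\'c. Asymptotic behavior of matrix coefficients of admissible representations. \emph{Duke Math. J.}, 49:869--930, 1982.

\bibitem[Clo03]{Clo03} L.~Clozel. D\'emonstration de la conjecture $\tau$. \emph{Invent. Math.}, 151:297--328, 2003.

\bibitem[CHH88]{CHH88} M.~Cowling, U.~Haagerup, and R.~Howe. Almost $L^2$ matrix coefficients. \emph{J. Reine Angew. Math.}, 387:97--110, 1988.

\bibitem[DEP25]{DEP25} R.~Dalal, S.~Evra, and O.~Parzanchevski. Multi-qubit golden gates. Preprint, 2025.

\bibitem[EGG23]{EGG23} S.~Evra, M.~Gerbelli-Gauthier, and H.~Gustafsson. The cohomological Sarnak--Xue density hypothesis for $\mathrm{SO}_5$. Preprint, 2023.

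\bibitem[EP22]{EP22} S.~Evra and O.~Parzanchevski. Ramanujan complexes and golden gates in $\mathrm{PU}(3)$. \emph{Geom. Funct. Anal.}, 32, 2022.

\bibitem[FGN24]{FGN24} M.~Fraczyk, A.~Gorodnik, and A.~Nevo. Automorphic density estimates and optimal Diophantine exponents. Preprint, 2024.

\bibitem[FHMM24]{FHMM24} M.~Fraczyk, G.~Harcos, P.~Maga, and D.~Mili\'cevi\'c. The density hypothesis for horizontal families of lattices. \emph{Amer. J. Math.}, 146, 2024.

\bibitem[GGN13]{GGN13} A.~Ghosh, A.~Gorodnik, and A.~Nevo. Diophantine approximation and automorphic spectrum. \emph{Int. Math. Res. Not.}, 2013.

\bibitem[GGN18]{GGN18} A.~Ghosh, A.~Gorodnik, and A.~Nevo. Best possible rates of distribution of dense lattice orbits in homogeneous spaces. \emph{J. Reine Angew. Math.}, 745, 2018.

\bibitem[GK17]{GK17} A.~Ghosh and D.~Kelmer. Shrinking targets for semisimple groups. \emph{Bull. Lond. Math. Soc.}, 49, 2017.

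\bibitem[GK23]{GK23} K.~Golubev and A.~Kamber. On Sarnak's density conjecture and its applications. \emph{Forum Math. Sigma}, 11, 2023.

\bibitem[JK24a]{JK24a} S.~Jana and A.~Kamber. Optimal Diophantine exponents for $\SL(n)$. \emph{Adv. Math.}, 443, 2024.

\bibitem[JK24b]{JK24b} S.~Jana and A.~Kamber. On the local $L^2$-bound of the Eisenstein series. \emph{Forum Math. Sigma}, 12, 2024.

\bibitem[Kel17]{Kel17} D.~Kelmer. Shrinking targets for discrete time flows on hyperbolic manifolds. \emph{Geom. Funct. Anal.}, 27, 2017.

\bibitem[KY19]{KY19} D.~Kelmer and S.~Yu. Shrinking target problems for flows on homogeneous spaces. \emph{Trans. Amer. Math. Soc.}, 372, 2019.

\bibitem[Kot86]{Kot86} R.~Kottwitz. Stable trace formula: elliptic singular terms. \emph{Math. Ann.}, 275:365--399, 1986.

\bibitem[Kot88]{Kot88} R.~Kottwitz. Tamagawa numbers. \emph{Ann. of Math. (2)}, 127:629--646, 1988.

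\bibitem[MS19]{MS19} S.~Marshall and S.~W. Shin. Endoscopy and cohomology in a tower of congruence manifolds for $\mathrm U(n,1)$. \emph{Forum Math. Sigma}, 7, 2019.

\bibitem[Oes82]{Oes82} J.~Oesterl\'e. R\'eduction modulo $p^n$ des sous-ensembles analytiques ferm\'es de $\mathbb Z_p^N$. \emph{Invent. Math.}, 66:325--341, 1982.

\bibitem[PS18]{PS18} O.~Parzanchevski and P.~Sarnak. Super-golden-gates for $\mathrm{PU}(2)$. \emph{Adv. Math.}, 327:869--901, 2018.

\bibitem[San81]{San81} J.-J. Sansuc. Groupe de Brauer et arithm\'etique des groupes alg\'ebriques lin\'eaires sur un corps de nombres. \emph{J. Reine Angew. Math.}, 327:12--80, 1981.

\bibitem[SX91]{SX91} P.~Sarnak and X.~Xue. Bounds for multiplicities of automorphic representations. \emph{Duke Math. J.}, 64:207--227, 1991.

\bibitem[ST16]{ST16} S.~W. Shin and N.~Templier. Sato--Tate theorem for families and low-lying zeros of automorphic $L$-functions. With appendices by R.~Kottwitz and by R.~Cluckers, J.~Gordon, and I.~Halupczok. \emph{Invent. Math.}, 203:1--177, 2016.

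\bibitem[Yun13]{Yun13} Z.~Yun. Orbital integrals and Dedekind zeta functions. In \emph{The legacy of Srinivasa Ramanujan}. Ramanujan Math. Soc., 2013.
\end{thebibliography}
\end{document}
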